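\documentclass[11pt]{amsart}
\usepackage[a4paper,hmargin=3.2cm,vmargin=3.5cm]{geometry}
\usepackage{amsmath,amssymb,mathrsfs,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand\CC{\mathbb{C}}
\newcommand\RR{\mathbb{R}}
\newcommand\NN{\mathbb{N}}
\newcommand\HH{\mathbb{H}}
\newcommand\BB{\mathbb{B}}
\newcommand\CP{\mathbb{CP}}
\newcommand\Cscr{\mathscr{C}}
\newcommand\ii{\mathfrak{i}}
\newcommand\CMC{\mathrm{CMC\text{-}1}}
\newcommand\SL{\mathrm{SL}_2(\CC)}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\begin{center}
{\bf\Large The topology of properly embedded\\[1mm] $\CMC$ surfaces in hyperbolic space}
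\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\begin{quote}
{\small
\noindent{\bf Abstract}\hspace*{0.1cm}
We prove that an open connected orientable surface can be properly embedded in hyperbolic $3$-space with constant mean curvature one ($\CMC$) unless it has finite positive genus and at most two ends. These are exactly the cases excluded by Collin, Hauswirth, and Rosenberg. In particular, there are properly embedded $\CMC$ surfaces of any genus with any number $n\ge3$ of ends, which settles a question of Pacard and Pimentel, and also of any genus with Cantor ends. The main tool is a gluing theorem for holomorphic spinor data which can be iterated, and which inserts arbitrarily many necks at a single degenerate point of tangency.

\smallskip
\noindent{\bf Keywords}\hspace*{0.1cm} $\CMC$ surface, Bryant surface, proper embedding, Cantor set, opening nodes

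\smallskip
\noindent{\bf Mathematics Subject Classification (2020)}\hspace*{0.1cm} 53A10, 53C42, 30F20.
}
\end{quote}

\section{Introduction}

Surfaces of constant mean curvature one ($\CMC$) in hyperbolic space $\HH^3$ can be described by holomorphic data, as Bryant \cite{Bryant} discovered in 1987. This has led to a complete existence theory for properly \emph{immersed} surfaces. Alarc\'on and Forstneri\v c \cite{AF} found proper conformal $\CMC$ immersions of all bordered Riemann surfaces, Castro-Infantes and Hidalgo \cite{CH} obtained examples with Cantor ends, and Alarc\'on and Hidalgo \cite{AH} finally showed that every open Riemann surface occurs.

These constructions do not control self-intersections in $\HH^3$, and \emph{embedded} surfaces are much more rigid. Collin, Hauswirth, and Rosenberg \cite{CHR} proved that a properly embedded $\CMC$ surface of finite topology has finite total curvature, and that each of its ends is regular and has a single limit point on the ideal boundary. By Alexandrov reflection \cite{dCL,LR}, such a surface is a horosphere if it has one end and a catenoid cousin if it has two. In both cases its genus is zero. One is led to the following question.

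\begin{problem}\label{p1}
{\em Which open surfaces admit a proper $\CMC$ embedding into $\HH^3$?}
\end{problem}

For finite topology this is the first question raised by Pacard and Pimentel in \cite{PP}. Our main result answers it for all surfaces. Note that a properly embedded surface in $\HH^3$ is necessarily orientable.

\begin{theorem}\label{th:main}
An open connected orientable surface admits a proper $\CMC$ embedding into $\HH^3$ if and only if it is not a surface of finite positive genus with one or two ends.
\end{theorem}

The necessity is the result of \cite{CHR} just recalled. We split the existence into two theorems.

\begin{theorem}\label{th:finite}
For all integers $g\ge0$ and $n\ge3$ there is a connected properly embedded $\CMC$ surface in $\HH^3$ of genus $g$ with $n$ ends.
\end{theorem}

Pacard and Pimentel \cite[Theorem 1]{PP} proved this when $2n\ge g+5$ by joining tangent horospheres with small catenoidal necks, as had been proposed in \cite{CHR}. Traizet \cite[Theorem 1]{T16} used Bryant's representation to turn any connected packing of $n$ horospheres with $m$ tangencies into an embedded surface of genus $m-n+1$. Two horospheres touch at most once, so the genus obtained in this way is bounded in terms of $n$, and it is at most one for $n=3$. The three-ended surfaces of arbitrary genus in \cite{CS} have a horospherical end, and so are not embedded by \cite{CHR}. To our knowledge, it was not known whether the number of ends of an embedded surface bounds its genus.

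The surfaces in Theorem \ref{th:finite} come from the following observation. There is one embedded catenoid cousin whose meridians have contact of fourth order, at the waist, with horospheres lying outside it. We show that any number of necks can be placed at such a point. After a small change of the catenoid cousin, the gap between the two surfaces has a shallow double well, and a row of necks is in equilibrium on the hump between the wells. The necks hold the two sheets apart by a distance which exceeds the depth of the wells by a logarithmic factor. This is why the resulting surface is embedded.

\begin{theorem}\label{th:infinite}
Every open connected orientable surface of infinite topological type admits a proper $\CMC$ embedding into $\HH^3$. The embedding can be chosen so that the induced conformal structure is parabolic.
\end{theorem}

Periodic examples of infinite topology are due to Karcher \cite{Karcher}, and an extension of the construction in genus zero and one to countably many horospheres is mentioned, without details, in \cite{PP}. Theorem \ref{th:infinite} has no analogue for minimal surfaces in $\RR^3$, the Euclidean cousins of $\CMC$ surfaces, since the properly embedded ones have countably many ends \cite{CKMR}. For mean curvature $0\le H<1$ in $\HH^3$ every orientable topology occurs, by work of Mart\'in and White \cite{MW} and Coskunuzer \cite{Cos}. Their surfaces are minimizers, and that method is not available at the critical value $H=1$.

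In particular, we obtain embedded surfaces with Cantor ends.

\begin{corollary}\label{co:cantor}
For every $g\ge0$ there are a compact Riemann surface $M$ of genus $g$ and a Cantor set $C\subset M$ such that $M\setminus C$ admits a proper conformal $\CMC$ embedding into $\HH^3$.
\end{corollary}

Unlike in the theorem for immersions in \cite{CH}, the complex structure of $M$ is not prescribed here, and we do not know whether it can be.

All these results are deduced in Section \ref{sec:proofs} from the gluing Theorem \ref{th:glue}. We use the spinor form of Bryant's representation, see \cite{BPS}. Opening nodes in this representation, and solving the period problem at the scale $t\log(1/t)$, are ideas of Traizet \cite{T16}, and our balancing equations are of the kind he introduced for minimal surfaces in \cite{T02}. Iterated connected sums of nondegenerate surfaces appear in \cite{MPP}, and the induction along an exhaustion is in the spirit of \cite{MW}. The proof of the gluing theorem is independent of these papers.

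\section{Preliminaries}\label{sec:prel}

\subsection{Notation and definitions}
We write $\ii=\sqrt{-1}$, and $\mathring R$ and $bR$ for the interior and the boundary of a domain $R$. We regard $\HH^3\subset\RR^4$ as the set of positive Hermitian matrices of determinant one,
\[
q=\begin{pmatrix}x_0+x_3&x_1+\ii x_2\\x_1-\ii x_2&x_0-x_3\end{pmatrix}
=\frac1h\begin{pmatrix}h^2+|w|^2&w\\ \bar w&1\end{pmatrix}.
\]
Here $(w,h)\in\CC\times(0,\infty)$ are the coordinates of the upper half-space model. The $\Cscr^r$ norm of maps $R\to\RR^4$ is denoted by $\|\cdot\|_{r,R}$. The group $\SL$ acts isometrically by $T\cdot q=TqT^*$, and a nonzero vector $a\in\CC^2$ determines the ideal point $[a]=a_1/a_2\in\CP^1$.

For $a,b\in\CC^2$ we define the trace-free matrices
\[
a^2=\begin{pmatrix}-a_1a_2&a_1^2\\-a_2^2&a_1a_2\end{pmatrix},\qquad a\odot b=(a+b)^2-a^2-b^2 .
\]
Thus $a^2v=\det(a,v)\,a$, and $(Ta)^2=Ta^2T^{-1}$ for $T\in\SL$. The matrix $a\odot b$ has the eigenvectors $a$ and $b$, with eigenvalues $\det(b,a)$ and $\det(a,b)$.

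Let $s$ be a holomorphic map from a planar domain to $\CC^2\setminus\{0\}$, and let $f$ be a map to $\HH^3$ with
\begin{equation}\label{eq:f}
df=Af+fA^*,\qquad A=s^2\,dz .
\end{equation}
Locally $f=FF^*$, where $F$ is a holomorphic null curve in $\SL$ with $dF=AF$. By \cite{Bryant}, $f$ is a conformal $\CMC$ immersion, and the geodesic ray leaving $f(z)$ in the direction of the mean curvature vector ends at $[s(z)]$. In half-space coordinates \eqref{eq:f} reads
\begin{equation}\label{eq:wh}
dw=(s_1-ws_2)^2dz-h^2\,\overline{s_2^2\,dz},\qquad dh=-2h\re\big(s_2(s_1-ws_2)\,dz\big).
\end{equation}
The \emph{transport} of $A$ along a path from $x$ to $y$ is the matrix $F(y)F(x)^{-1}$. It takes $f(x)$ to $f(y)$.

For a point $q=(w,h)$ and an ideal point $\xi$ put
\begin{equation}\label{eq:m}
m(q,\xi)=\frac{2h(\xi-w)}{h^2-|\xi-w|^2}\in\CC=\RR^2 .
\end{equation}
The geodesic from $q$ to $\xi$ starts in the direction $(2h(\xi-w),|\xi-w|^2-h^2)$. Hence $m(q,\xi)$ is the gradient at $w$ of any graph $h=u(w)$ through $q$ which is orthogonal to that geodesic. The function $m$ is smooth for $q$ near $(0,1)$ and $\xi$ near $0$ or $\infty$. For such $q$, and for $\xi^+$ near $\infty$ and $\xi^-$ near $0$, the equation $m(q,\xi^+)=m(q,\xi^-)$ has rank two in $q$ and says that $q$ lies on the geodesic joining $\xi^+$ and $\xi^-$.

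We now describe our Riemann surfaces. Consider a finite graph, which may be disconnected and have multiple edges. For an oriented edge $e$, let $v(e)$ be its origin and $\bar e$ its reverse. To each vertex $v$ we attach a copy $M_v$ of $\CC$ or of $\CC^*=\CC\setminus\{0\}$.

\begin{definition}\label{def:param}
A \emph{parameter} $\lambda$ on the graph consists of
\begin{itemize}
\item a map $\sigma_v\colon M_v\to\CC^2$ for each vertex, of the form $c_v$ if $M_v=\CC$ and $c_v+d_v/z$ if $M_v=\CC^*$, where $c_v,d_v\in\CC^2\setminus\{0\}$;
\item a point $p_e\in M_{v(e)}$ and a number $\tau_e=-\tau_{\bar e}\in\CC^*$ for each oriented edge.
\end{itemize}
We require that there be pairwise disjoint closed discs $D_e\subset M_{v(e)}$, with centres $p_e$ and radii $r_e$, such that $\sum_e|\tau_e|/r_e<1/2$.
\end{definition}

The parameters form an open set in a complex vector space. Remove the discs $|z-p_e|<|\tau_e|$ from $\bigsqcup_vM_v$, and glue their boundary circles, the \emph{waists}, in pairs by the maps $\iota_e(z)=p_{\bar e}-\tau_e^2/(z-p_e)$. The result is a finitely punctured compact Riemann surface $M_\lambda$, possibly disconnected. Set
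\[
(L_e\psi)(z)=\frac{\tau_e}{z-p_e}\,\psi(\iota_e(z)).
\]
Then $L_eL_{\bar e}$ is the identity and $(L_e\psi)^2dz=\iota_e^*(\psi^2dz)$. Consider the linear system
\begin{equation}\label{eq:system}
\varphi_e=L_e\psi_{\bar e},\qquad\text{where}\quad \psi_e=\sigma_{v(e)}+\sum_{e'\ne e,\ v(e')=v(e)}\varphi_{e'},
\end{equation}
for continuous maps $\varphi_e\colon\CP^1\setminus\mathring D_e\to\CC^2$ which are holomorphic in the interior. It makes sense because $\iota_e$ maps $\CP^1\setminus\mathring D_e$ into $\mathring D_{\bar e}$. In the norm $\sum_e\sup|\varphi_e|$, the right hand side is a contraction with constant less than $1/2$. So there is a unique solution. It is given by a Neumann series, which does not involve the radii and depends holomorphically on $\lambda$. The first equation extends $\varphi_e$ to $|z-p_e|>|\tau_e|^2/r_{\bar e}$, hence across the waist.

The \emph{spinor} $s_\lambda$ is the collection of maps $s_v=\sigma_v+\sum_{v(e)=v}\varphi_e$. Near the waist of $e$ we have $L_es_{v(\bar e)}=L_e(\psi_{\bar e}+\varphi_{\bar e})=\varphi_e+\psi_e=s_{v(e)}$. Therefore $A_\lambda=s_\lambda^2\,dz$ is a well defined holomorphic $1$-form on $M_\lambda$. At a puncture we use the coordinate $\zeta=z$ or $\zeta=-1/z$. Then $A_\lambda=(a(\zeta)/\zeta)^2d\zeta$, where $a$ is holomorphic and $a(0)$ is $d_v$ or $c_v$. We call $[a(0)]$ the \emph{ideal point} of the puncture, and set
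\begin{equation}\label{eq:mu}
\mu^2=1-4\det(a(0),a'(0)).
\end{equation}

A \emph{configuration} is a pair $(\lambda,f)$, where $f\colon M_\lambda\to\HH^3$ solves \eqref{eq:f} for $A_\lambda$. A \emph{spine} of $M_\lambda$ is a finite $1$-complex $\Gamma$ with a homotopy equivalence $\Gamma\to M_\lambda$. When $\lambda$ varies slightly we deform the spine with it, keeping its vertices fixed or moving them holomorphically. The transport $T_\gamma(\lambda)$ along an edge $\gamma$ of $\Gamma$ is then holomorphic in $\lambda$. Recording the values $q=(q_x)$ of $f$ at the vertices of $\Gamma$ identifies configurations with solutions $(\lambda,q)$ of the \emph{period equations}
\begin{equation}\label{eq:period}
T_\gamma(\lambda)\cdot q_x=q_y\qquad\text{for each edge $\gamma$ of $\Gamma$, going from $x$ to $y$}.
\end{equation}
These are three real equations for each edge. Distances between configurations are measured in the variables $(\lambda,q)$.

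\begin{definition}\label{def:regular}
A configuration $(\lambda,f)$ is \emph{regular} if
\begin{enumerate}[label=\rm(R\arabic*)]
\item\label{R1} $s_\lambda$ has no zeros on $M_\lambda$;
\item\label{R2} the punctures have distinct ideal points, and $\mu^2\notin(-\infty,0]$ at each of them;
\item\label{R3} the period equations have surjective differential with respect to $(\lambda,q)$ at the given solution.
\end{enumerate}
It is \emph{embedded} if in addition $M_\lambda$ is connected and $f$ is injective.
\end{definition}

Condition \ref{R3} does not depend on the spine. Indeed, the transports make $f^*T\HH^3$ a local system $\mathcal V$, and the derivative of \eqref{eq:period} in $q$ is the coboundary map of $\Gamma$ with coefficients in $\mathcal V$. So \ref{R3} says that the variations of $\lambda$ map onto $H^1(M_\lambda;\mathcal V)$. This map is intrinsic: it takes the cohomology class of the variation of the holonomy, whose coefficients are Killing fields, and evaluates these fields at $f$.

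\begin{remark}\label{rem:loop}
Suppose that an edge of $\Gamma$ is a loop whose transport $T$ is conjugate to $\pm\diag(e^{2\pi\ii\kappa},e^{-2\pi\ii\kappa})$, with $2\kappa\notin\mathbb Z$. In half-space coordinates which diagonalize $T$, and depend smoothly on it, the equation $T\cdot q=q$ reads $(e^{4\pi\ii\kappa}-1)w=0$ and $e^{-4\pi\im\kappa}=1$. Hence, without affecting \ref{R3}, we may replace it by the conditions that $\im\kappa=0$ and that $q$ lie on the geodesic joining the two eigenlines of $T$.
\end{remark}

\subsection{Technical lemmas}
The first lemma describes the ends. It shows in particular that an embedded configuration is a proper $\CMC$ embedding.

\begin{lemma}\label{lem:ends}
Let $a$ be holomorphic on $|\zeta|\le r$ with $a(0)\ne0$, and assume that \eqref{eq:mu} has a root with $\re\mu>0$. Let $f$ solve \eqref{eq:f} on $0<|\zeta|\le r$ with $s=a/\zeta$.
\begin{enumerate}[label=\rm(\roman*)]
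\item\label{e1} $f(\zeta)\to[a(0)]$ as $\zeta\to0$.
\item\label{e2} If $[a(0)]=\infty$, then near the puncture $f$ parametrizes a graph $h=u(w)$ over a punctured neighbourhood of $w=\infty$. Its mean curvature vector points upwards, and $u/|w|$, $|\nabla u|$, and $u|\nabla^2u|$ tend to $0$ as $w\to\infty$.
\item\label{e3} Let $(a_n,f_n)$ be pairs of the same kind which converge to $(a,f)$ uniformly on $|\zeta|=r$. Then $f_n(\zeta_n)\to[a(0)]$ whenever $\zeta_n\to0$, and for large $n$ the maps $f_n$ are injective on a punctured disc independent of $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
After an isometry, $s=(\alpha/\zeta,\beta)$ with $\alpha,\beta$ holomorphic, $\alpha(0)\ne0$, and $\mu^2=1-4\alpha(0)\beta(0)$. Write $f=FF^*$ on the universal cover. The monodromy of $F$ is right multiplication by a unitary matrix. The map $\widetilde F=\diag(\zeta^{1/2},\zeta^{-1/2})F$ solves
\begin{equation}\label{eq:fuchs}
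\zeta\widetilde F'=\begin{pmatrix}\frac12-\alpha\beta&\alpha^2\\-\beta^2&\alpha\beta-\frac12\end{pmatrix}\widetilde F,
\end{equation}
and at $\zeta=0$ this matrix has the eigenvalues $\pm\mu/2$. As $\re\mu>0$, the method of Frobenius gives a nonzero solution which is $\zeta^{\mu/2}$ times a holomorphic vector. Multiplying $F$ on the right by an element of $\mathrm{SU}(2)$, we may assume that the second column of $\widetilde F$ has this form. The monodromy is then triangular and unitary, so it is diagonal and $\mu$ is real. By Gronwall's inequality, all solutions of \eqref{eq:fuchs} are $O(|\zeta|^{-\mu/2})$ on sectors. Thus
\begin{equation}\label{eq:Phi}
F=\diag(\zeta^{-1/2},\zeta^{1/2})\,\Phi(\zeta)\,\diag(\zeta^{-\mu/2},\zeta^{\mu/2}),
\end{equation}
where $\Phi$ is single valued and bounded, hence holomorphic on the disc, and $\det\Phi=1$. The first column of $\Phi(0)$ is an eigenvector for $-\mu/2$, which gives
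\begin{equation}\label{eq:eigen}
(1+\mu)^2\Phi_{11}(0)+4\alpha(0)^2\Phi_{21}(0)=0 .
\end{equation}
So neither entry of this column vanishes. From \eqref{eq:Phi} we get
\[
\frac1w=\zeta\,\frac{|\Phi_{21}|^2+|\zeta|^{2\mu}|\Phi_{22}|^2}{\Phi_{11}\overline{\Phi_{21}}+|\zeta|^{2\mu}\Phi_{12}\overline{\Phi_{22}}},\qquad
h=\frac{|\zeta|^{\mu-1}}{|\Phi_{21}|^2+|\zeta|^{2\mu}|\Phi_{22}|^2}.
\]
Hence $1/w$ extends by $0$ to the origin, and its differential is $\frac{\Phi_{21}(0)}{\Phi_{11}(0)}d\zeta+O(|\zeta|+|\zeta|^{2\mu})$. It is therefore injective and orientation preserving near $0$. This gives \ref{e1} and the graph in \ref{e2}. The same formulas give $|\nabla^ju|=O(|w|^{1-\mu-j})$ for $j=0,1,2$. By \eqref{eq:wh}, preserving orientation means that $|[s]-w|>h$, that is, the ray towards $[s]$ starts upwards. This proves \ref{e2}.

For \ref{e3}, normalize the $a_n$ by a convergent sequence of isometries. The matrices $\Phi_n$ are uniformly bounded on $|\zeta|=r$ because the $f_n$ are, and hence on the whole disc. By $\det\Phi_n=1$ and \eqref{eq:eigen}, both entries of the first column of $\Phi_n(0)$ are bounded away from zero. Since $\mu_n\to\mu>0$, the above estimates for $1/w$ are uniform in $n$.
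\end{proof}

We say that a horoball \emph{touches} a $\CMC$ surface if they meet in exactly one point, at which the surface and the horosphere have opposite mean curvature vectors and the difference of their second fundamental forms, taken with the same normal, is definite. Two externally tangent horoballs touch each other's boundaries in this sense.

\begin{lemma}\label{lem:balls}
Let $(\lambda,f)$ be an embedded configuration and $\BB\subset\HH^3$ a compact set.
\begin{enumerate}[label=\rm(\roman*)]
\item\label{b1} Every neighbourhood of a puncture contains a point at whose image some horoball touches $f(M_\lambda)$.
\item\label{b2} Given neighbourhoods of two distinct punctures, there are horoballs $H_1,\dots,H_N$ such that $H_1$ and $H_N$ are as in \ref{b1} for these neighbourhoods, the others miss $f(M_\lambda)$, consecutive ones are externally tangent, and nonconsecutive ones are disjoint.
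\end{enumerate}
In both cases the horoballs can be chosen disjoint from $\BB$, with centres different from the ideal points of the punctures.
\end{lemma}

\begin{proof}
Place the ideal point of the puncture at $\infty$. By Lemma \ref{lem:ends} and \ref{R2}, $f(M_\lambda)$ is the union of the graph of $u$ and a set which is bounded in the Euclidean sense. Apply the isometry $(w,h)\mapsto(w-w_0,h)/u(w_0)$. As $w_0\to\infty$, the surface converges in $\Cscr^2$ on compact sets to $h=1$, while the bounded set and $\BB$ leave the cylinder $|w|\le2$. For large $|w_0|$ we take the horoball tangent to the graph from below at $(0,1)$. Its Euclidean radius is close to $1/2$, so the height of the graph over its upper hemisphere is strictly convex. This proves \ref{b1}.

For \ref{b2}, choose $H_1$ and $H_N$ in this way. They are disjoint when they are close to the two ideal points. Take half-space coordinates in which their centres are real numbers $\xi<\xi'$ and $[\xi,\xi']$ contains no ideal point of a puncture. Then a Euclidean neighbourhood of $[\xi,\xi']$ misses $f(M_\lambda)\cup\BB$. Horoballs of Euclidean diameters $d_1,d_2$ are tangent if the distance between their centres is $\sqrt{d_1d_2}$, and disjoint if it is larger. Let $d,d'$ be the diameters of $H_1,H_N$. For large $N$ define $\varepsilon>0$ by
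\[
\sqrt{d\varepsilon}+(N-3)\varepsilon+\sqrt{d'\varepsilon}=\xi'-\xi .
\]
For $1<j<N$, let $H_j$ have diameter $\varepsilon$ and centre $\xi+\sqrt{d\varepsilon}+(j-2)\varepsilon$. Since $\varepsilon\to0$ as $N\to\infty$, these horoballs are as required.
\end{proof}

The last lemma provides the positions of the necks at a degenerate tangency.

\begin{lemma}\label{lem:balance}
Given $k\in\NN$ and $P_0>0$, there is $\eta=\eta(k,P_0)>0$ such that
\[
\mathcal W(X)=\sum_{j=1}^k\big(P_0X_j^4-\eta X_j^2\big)+4\sum_{i<j}\log(X_j-X_i)
\]
has a nondegenerate critical point in $\{X_1<\dots<X_k\}\subset\RR^k$.
\end{lemma}

\begin{proof}
Put $X=Y/\sqrt\eta$. Up to a constant, $\mathcal W$ is the sum of $P_0\eta^{-2}\sum Y_j^4$ and $-\sum Y_j^2+4\sum_{i<j}\log(Y_j-Y_i)$. The latter function has negative definite Hessian and tends to $-\infty$ at the boundary of the domain and at infinity. Its maximum is nondegenerate, and so it persists for large $\eta$.
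\end{proof}

\section{Gluing at points of tangency}\label{sec:glue}

In this section we prove the gluing theorem and apply it in two situations. Throughout, $t>0$ is small and
\[
\rho=t^{1/4},\qquad \ell=t\log(1/t),\qquad\text{so that}\quad t\ll\ell\ll\rho^3 .
\]

Let $(\lambda^0,f^0)$ be a regular configuration. A \emph{contact} is a pair of points $o^+,o^-\in M_{\lambda^0}$, outside the discs $D_e$, which have the same image and opposite mean curvature vectors. When working at a contact we apply an isometry after which
\begin{equation}\label{eq:normal}
f^0(o^\pm)=(0,1),\qquad a^+:=s_{\lambda^0}(o^+)=(\alpha,0),\qquad a^-:=s_{\lambda^0}(o^-)=(0,\beta).
\end{equation}
By \eqref{eq:wh}, $dh=0$ at both points, and
\begin{equation}\label{eq:dw}
dw=\alpha^2dz\ \text{ at }o^+,\qquad dw=-\overline{\beta^2dz}\ \text{ at }o^- .
\end{equation}
So the two sheets are graphs $h=u_0^\pm(w)$ over a small disc about $w=0$. For a family of nearby configurations $(\lambda_t^0,f_t^0)$ we denote the corresponding functions by $u_t^\pm$. We consider two types of contacts, and give each contact a multiplicity $k$.
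\begin{enumerate}[label=\rm(\Roman*)]
\item\label{I} The Hessian of $u_0^+-u_0^-$ at $0$ is positive definite, $u_t^\pm-u_0^\pm=O(\ell)$ with all derivatives, and $(u_t^+(0)-u_t^-(0))/\ell$ has a limit $\vartheta>0$. Here $k=1$.
\item\label{II} For some $k\in\NN$ we have, writing $w=x+\ii y$ and $\varepsilon=\eta\rho^2$,
\[
u_t^+=1+(k+3)\ell,\qquad u_t^-=1+\varepsilon x^2-x^4P(\varepsilon,x,y)-y^2Q(\varepsilon,x,y).
\]
Here $P$ and $Q$ are smooth, their values $P_0$ and $Q_0$ at the origin are positive, and $\eta=\eta(k,P_0)$ is given by Lemma \ref{lem:balance}.
\end{enumerate}

\begin{theorem}\label{th:glue}
Let $(\lambda^0,f^0)$ be a regular configuration whose image is connected and which is injective except for finitely many pairwise disjoint contacts. Let $(\lambda^0_t,f^0_t)$ be configurations at distance $O(\rho^2)$ from it, for which every contact is of type \ref{I} or \ref{II}. For each contact, add to the graph $k$ edges joining the vertices that carry $o^+$ and $o^-$.

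Then, for small $t$, there is an embedded configuration $(\lambda_t,f_t)$ on the new graph with the following properties.
\begin{enumerate}[label=\rm(\alph*)]
\item\label{ga} As an oriented smooth surface, $M_{\lambda_t}$ is obtained from $M_{\lambda^0}$ by removing, for each contact, $k$ discs near $o^+$ and $k$ discs near $o^-$, and gluing the boundaries of the former to those of the latter. The discs shrink to $o^\pm$ as $t\to0$.
\item\label{gb} As $t\to0$, $f_t\to f^0$ smoothly on compact sets disjoint from the contacts, and uniformly in the Euclidean metric of the ball model.
\end{enumerate}
\end{theorem}

\begin{proof}
We write the formulas for one contact, with $i,j\in\{1,\dots,k\}$. All contacts are treated at the same time in the same way.

Fix small closed discs $B^\pm$ centred at $o^\pm$, disjoint from each other and from the $D_e$. Let $\mathcal L^\pm\subset\CC$ be the real line which \eqref{eq:dw} maps to the real axis, and choose $z_*^\pm\in bB^\pm$ with $z_*^\pm-o^\pm$ orthogonal to $\mathcal L^\pm$. Take an embedded spine $\Gamma$ of $M_{\lambda^0}$ which meets $B^\pm$ only at $z_*^\pm$ and has these points among its vertices. Write its period equations as $\Pi(\lambda,q)=0$, and let $q^0$ and $q_t^0$ correspond to $f^0$ and $f^0_t$.

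From now on $\lambda$ is a parameter on the old graph and $(\lambda,q)$ is close to $(\lambda^0,q^0)$, but it need not solve $\Pi=0$. Let $f_{\lambda,q}$ be the solution of \eqref{eq:f} for $A_\lambda$ on $B^\pm$ whose value at $z^\pm_*$ is given by $q$. It parametrizes part of a graph $h=u^\pm(w)$, which is defined over a fixed disc and depends smoothly on $(\lambda,q)$.

The $j$-th new edge gets points $p_j^\pm\in B^\pm$ and numbers $\pm\tau_j$. We put
\[
\kappa_j=-\alpha\beta\tau_j,\qquad J=\diag(1,-1),\qquad\text{so that}\quad \tau_j\,a^+\odot a^-=\kappa_jJ,
\]
and let $w_j^\pm$ be the $w$-coordinate of $f_{\lambda,q}(p_j^\pm)$. The \emph{normalized variables} are
\[
(\lambda-\lambda^0)/\rho,\qquad (q-q^0)/\rho,\qquad (p_j^\pm-o^\pm)/\rho,\qquad \kappa_j/t .
\]
They range over a small neighbourhood, independent of $t$, of a point which will be determined in Step 4. At that point the first two variables vanish, the third ones are distinct points of $\mathcal L^\pm$, and the last ones are positive. All estimates below are uniform on this neighbourhood.

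\smallskip
\noindent\emph{Step 1: The spinor.}
Give the new edges discs of radius $c\rho$, with $c>0$ small. The sum in Definition \ref{def:param} increases by $O(t/\rho)$, so we have a parameter on the new graph. Let $s$ be its spinor, and let $\varphi_j^\pm,\psi_j^\pm$ be the functions in \eqref{eq:system} for the new edges.

The solution of \eqref{eq:system} is uniformly bounded, so $\varphi_j^\pm=O(t/|z-p_j^\pm|)$. The functions $\varphi_e$ of the old edges therefore solve the old system up to $O(t)$, and they differ from its solution by $O(t)$. Thus $s=s_\lambda+O(t)$ outside the discs $B^\pm$, and
\begin{equation}\label{eq:s}
s=s_\lambda+\sum_i\varphi_i^\pm+O(t)\quad\text{on }B^\pm .
\end{equation}
In the same way, $\psi_j^\pm=s_\lambda+O(t/\rho)=a^\pm+O(\rho)$ on $|z-p_j^\pm|\le c\rho$. In particular, the derivative of $\psi_j^\pm$ is bounded on the concentric disc of half the radius. Inserting this in \eqref{eq:system} gives
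\begin{equation}\label{eq:phi}
\varphi_j^\pm(z)=\pm\frac{\tau_j}{z-p_j^\pm}\big(a^\mp+O(\rho)\big)\quad\text{for }|z-p_j^\pm|\ge t\rho,
\end{equation}
and then
\begin{equation}\label{eq:b}
b_j^\pm:=\psi_j^\pm(p_j^\pm)=s_\lambda(p_j^\pm)\pm\sum_{i\ne j}\frac{\tau_i\,a^\mp}{p_j^\pm-p_i^\pm}+O(t).
\end{equation}
On and outside the waists, the first component of $s$ on $B^+$ is close to $\alpha$, and the second component on $B^-$ is close to $\beta$. So \ref{R1} holds for the new parameter. Condition \ref{R2} holds by continuity.

\smallskip
\noindent\emph{Step 2: Transport towards the necks.}
Let $z\in B^\pm$ lie on or outside the waists, and set $\delta(z)=\min_i|z-p_i^\pm|$. Since $s_\lambda(z)=a^\pm+O(\rho+|z-p_i^\pm|)$, equations \eqref{eq:s} and \eqref{eq:phi} give
\begin{equation}\label{eq:A}
s^2-s_\lambda^2=\pm\sum_i\frac{\kappa_iJ}{z-p_i^\pm}+O\Big(t+\frac{t\rho}\delta+\frac{t^2}{\delta^2}\Big).
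\end{equation}
Join $z_*^\pm$ to $z$ by a segment, modified by at most $k$ arcs along the waists. On such a path $\int|dz|/\delta=O(\log(1/t))$, $\int|dz|/\delta^2=O(1/t)$, and $\arg(z-p_i^\pm)$ changes by a bounded amount. So the error term in \eqref{eq:A} has integral $O(t)$.

Let $T(z)$ and $T_\lambda(z)$ be the transports of $s^2dz$ and $s_\lambda^2dz$ along this path. Then $W=T_\lambda^{-1}T$ solves $W'=EW$, where $E=T_\lambda^{-1}(s^2-s_\lambda^2)T_\lambda$ and $\int|E|\,|dz|=O(\ell)$. Hence $W=I+\int E\,dz+O(\ell^2)$. As $T_\lambda(z)=T_\lambda(p_i^\pm)+O(|z-p_i^\pm|)$, we find
\[
W(z)=I\pm\sum_i\kappa_i\log|z-p_i^\pm|\;T_\lambda(p_i^\pm)^{-1}J\,T_\lambda(p_i^\pm)+O(t).
\]
Since $r\log r$ is bounded for small $r$, it follows that
\begin{equation}\label{eq:T}
T(z)=\Big(I\pm\sum_i\kappa_i\log|z-p_i^\pm|\,J+O(t)\Big)T_\lambda(z).
\end{equation}
The matrix $\exp(\nu J)$ acts by $(w,h)\mapsto(e^{2\nu}w,e^{2\re\nu}h)$, and $f_{\lambda,q}(z)$ is within $O(\rho+|z-p_i^\pm|)$ of $(0,1)$. Writing $f_{\lambda,q}(z)=(w,u^\pm(w))$, we conclude that
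\begin{equation}\label{eq:height}
T(z)\cdot q_{z_*^\pm}=\Big(w,\ u^\pm(w)\pm2\sum_i\re\kappa_i\,\log|z-p_i^\pm|\Big)+O(t).
\end{equation}

The points $p_j^++\tau_j$ and $p_j^--\tau_j$ are glued to each other, and we take this point as the base point of the $j$-th waist. Join $z_*^\pm$ to it by going straight towards $p_j^\pm$ and then along the waist. By the choice of $z_*^\pm$, this path avoids the other waists. Since $\log|p_i^\pm-p_j^\pm|=\frac14\log t+O(1)$ for $i\ne j$, formula \eqref{eq:T} shows that its transport is
\begin{equation}\label{eq:Tj}
T_j^\pm=\Big(I\mp\log(1/t)\Big(\kappa_j+\frac14\sum_{i\ne j}\kappa_i\Big)J+O(t)\Big)T_\lambda(p_j^\pm).
\end{equation}
We set $q_j^\pm=T_j^\pm\cdot q_{z_*^\pm}$.

\smallskip
\noindent\emph{Step 3: The period equations.}
On the $j$-th waist we have $s=b_j^++\tau_jb_j^-/(z-p_j^+)+O(t)$, by Step 1. This function is bounded and the waist has length $O(t)$. So the transport around the waist is $I+\oint s^2dz+O(t^2)$. By the residue theorem it equals
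\begin{equation}\label{eq:N}
\exp(2\pi\ii\tau_jN_j),\qquad N_j=b_j^+\odot b_j^-+O(t),\qquad \operatorname{tr}N_j=0 .
\end{equation}

The error terms in \eqref{eq:b}, \eqref{eq:Tj}, and \eqref{eq:N} are holomorphic in $\lambda$, the $p_i^\pm$, and the $\tau_i$. So are the changes of size $O(t)$ in the transports along $\Gamma$. By Cauchy's estimates, on a smaller neighbourhood their derivatives in the normalized variables obey the same bounds. \emph{In the rest of this step, every $O(\cdot)$ also bounds the first derivatives in the normalized variables.}

The eigenvalues of $\tau_jN_j$ are $\pm(\kappa_j+O(t\rho))$, and its eigenlines $\xi_j^\pm$ are within $O(t)$ of $[b_j^\pm]$. By \eqref{eq:dw},
\[
w_j^+-w_i^+=\alpha^2(p_j^+-p_i^+)+O(\rho^2),\qquad \overline{w_j^--w_i^-}=-\beta^2(p_j^--p_i^-)+O(\rho^2).
\]
Thus \eqref{eq:b} gives
\begin{align*}
\frac1{\xi_j^+}&=\frac1{[s_\lambda(p_j^+)]}-\sum_{i\ne j}\frac{\kappa_i}{w_j^+-w_i^+}+O(t),\\
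\xi_j^-&=[s_\lambda(p_j^-)]-\sum_{i\ne j}\frac{\kappa_i}{\overline{w_j^--w_i^-}}+O(t).
\end{align*}
The sums are $O(\rho^3)$. At the point $(0,1)$, the function \eqref{eq:m} is $-2/\bar\xi$ to first order at $\xi=\infty$, and $2\xi$ to first order at $\xi=0$. Moreover, $q_j^\pm=f_{\lambda,q}(p_j^\pm)+O(\ell)$ and $m(f_{\lambda,q},[s_\lambda])=\nabla u^\pm$. Therefore
\begin{equation}\label{eq:mm}
m(q_j^+,\xi_j^+)-m(q_j^-,\xi_j^-)=\nabla u^+(w_j^+)-\nabla u^-(w_j^-)+\mathcal F_j+O(\ell),
\end{equation}
where
\[
\mathcal F_j=2\sum_{i\ne j}\bigg(\frac{\bar\kappa_i}{\overline{w_j^+-w_i^+}}+\frac{\kappa_i}{\overline{w_j^--w_i^-}}\bigg).
\]

A spine of the new surface consists of $\Gamma$, the new waists, and the paths to their base points. The equation for the path from $z_*^+$ only determines the value at the base point, and we use it to eliminate that unknown. The other path then gives $q_j^+=q_j^-$. For the waist we use Remark \ref{rem:loop}; given that $q_j^+=q_j^-$, the condition on the axis is the vanishing of \eqref{eq:mm}. None of these operations affects \ref{R3}. The period equations now have the form
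\begin{align}
\Pi(\lambda,q)&=O(t),\label{E0}\\
w_j^+-w_j^-&=O(t),\label{E1}\\
u^+(w_j^+)-u^-(w_j^-)-\log(1/t)\,\re\Big(4\kappa_j+\sum_{i\ne j}\kappa_i\Big)&=O(t),\label{E2}\\
\im\kappa_j&=O(t\rho),\label{E3}\\
\nabla u^+(w_j^+)-\nabla u^-(w_j^-)+\mathcal F_j&=O(\ell).\label{E4}
\end{align}

\smallskip
\noindent\emph{Step 4: Solving the equations.}
By \ref{R3} there is a real linear subspace $\mathcal U$ of the space of $(\lambda,q)$ on which the differential $d\Pi$ at $(\lambda^0,q^0)$ is an isomorphism. We use $w_j^\pm$ as a coordinate for $p_j^\pm$, and substitute
\[
(\lambda,q)=(\lambda_t^0,q_t^0)+\ell U,\qquad \kappa_j=tK_j,\qquad U\in\mathcal U,\quad K_j\in\CC .
\]
At a contact of type \ref{I} we put $w_1^\pm=\rho^3Z^\pm$ with $Z^\pm\in\CC$. At a contact of type \ref{II} we put
\[
w_j^-=\rho X_j+\ii\rho^3Y_j,\qquad w_j^+=w_j^-+\rho^3Z_j,
\]
with $X_1<\dots<X_k$ and $Y_j$ real, and $Z_j\in\CC$. On compact sets of these unknowns, the normalized variables converge as $t\to0$ and have bounded derivatives.

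Divide \eqref{E0}--\eqref{E4} by $\ell$, $\rho^3$, $\ell$, $t$, and $\rho^3$, respectively. Then all the error terms tend to zero in $\Cscr^1$. We have $\Pi(\lambda_t^0,q_t^0)=0$ and $u^\pm=u_t^\pm+\ell\,\dot u^\pm_U+o(\ell)$, where $\dot u_U^\pm$ is linear in $U$. Put $\Lambda(U)=\dot u_U^+(0)-\dot u_U^-(0)$. The divided system converges in $\Cscr^1$ to the following one. First, $d\Pi(U)=0$. Next, at a contact of type \ref{I},
\begin{gather*}
Z^+-Z^-=0,\qquad \vartheta+\Lambda(U)-4\re K_1=0,\qquad \im K_1=0,\\
\nabla^2u_0^+(0)Z^+-\nabla^2u_0^-(0)Z^-=0 .
\end{gather*}
Finally, at a contact of type \ref{II}, where $u_t^-(w_j^-)=1+O(t)$,
\begin{gather*}
Z_j=0,\qquad k+3+\Lambda(U)-\re\Big(4K_j+\sum_{i\ne j}K_i\Big)=0,\qquad \im K_j=0,\\
4P_0X_j^3-2\eta X_j+4\sum_{i\ne j}\frac{\re K_i}{X_j-X_i}+2\ii Q_0Y_j=0 .
\end{gather*}

A solution is given by $U=0$, by $Z^\pm=0$ and $K_1=\vartheta/4$ for type \ref{I}, and by $Z_j=0$, $Y_j=0$, $K_j=1$, and the critical point $X$ of Lemma \ref{lem:balance} for type \ref{II}. This solution determines the point around which the normalized variables range. The differential of the limit system there is block triangular. Its diagonal blocks are $d\Pi|_{\mathcal U}$, nonzero multiples of the identity, the Hessian of $u_0^+-u_0^-$ for type \ref{I}, and the positive definite matrix $(1+3\delta_{ij})$ and the Hessian of $\mathcal W$ for type \ref{II}. So it is invertible.

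For small $t$, the divided system therefore has a solution which tends to the one above and at which its differential is invertible. We obtain a configuration $(\lambda_t,f_t)$. It satisfies \ref{R3}, since the differential is already onto when the unknowns are restricted as above. By Step 1 it is regular.

The old part of $\lambda_t$ tends to $\lambda^0$. We identify the two corresponding surfaces by diffeomorphisms which tend to the identity and equal it outside the old discs $D_e$. This gives \ref{ga}, and $M_{\lambda_t}$ is connected because the image of $f^0$ is. Property \ref{gb} follows from Step 1 on compact sets away from the contacts, from \eqref{eq:height} on $B^\pm$, and from Lemma \ref{lem:ends}\ref{e3} near the punctures.

\smallskip
\noindent\emph{Step 5: Embeddedness.}
All quantities are now evaluated at the solution. Let $u=u^+-u^-$. We claim that, on a fixed small disc about $0$ and for all $j$,
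\begin{equation}\label{eq:well}
u(w)\ge u(w_j^-)-Ct ,
\end{equation}
with $C$ independent of $t$. For type \ref{I}, $u$ is uniformly convex and $\nabla u(w_1^-)=O(\rho^3)$, so even $u\ge u(w_1^-)-C\rho^6$. For type \ref{II}, equation \eqref{E0} gives $\ell U=O(t)$, whence $u=u_t^+-u_t^-+O(t)$. Thus $u(w_j^-)=(k+3)\ell+O(t)$, and \eqref{eq:well} follows from
\[
-\eta\rho^2x^2+\tfrac12P_0x^4\ge-\eta^2t/(2P_0).
\]

Suppose that, along a sequence $t\to0$, there are points $z\ne z'$ of $M_{\lambda_t}$ with $f_t(z)=f_t(z')$. We pass to subsequences freely. By \ref{ga}, $z$ and $z'$ have limits in the compactification of $M_{\lambda^0}$. By \ref{gb} and \ref{R2}, the limits coincide or form a contact. A common limit cannot be a puncture, by Lemma \ref{lem:ends}\ref{e3}. Nor can it be any other point outside the contacts, since near such a point $f_t$ converges smoothly to an immersion. So both limits belong to one contact $\{o^+,o^-\}$, and $f_t(z)$ and $f_t(z')$ are given by \eqref{eq:height}. We show that
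\begin{equation}\label{eq:neck}
\text{for some $j$, each of $z,z'$ is within $O(t)$ of $p_j^+$ or of $p_j^-$}.
\end{equation}

Assume first that $z$ and $z'$ lie in the same disc $B^\pm$. Comparing $w$-coordinates in \eqref{eq:height} gives $z-z'=O(t)$. If $\delta(z)/t\to\infty$, then on the segment from $z$ to $z'$ we have $s\to a^\pm$ and $f_t\to(0,1)$ uniformly. By \eqref{eq:wh}, the differential of the $w$-coordinate of $f_t$ converges uniformly there to the isomorphism \eqref{eq:dw}, so $f_t(z)\ne f_t(z')$. Hence $\delta(z)=O(t)$, and \eqref{eq:neck} holds.

Assume now that $z\in B^+$ and $z'\in B^-$. The $w$-coordinates $w$ and $w'$ of $f_{\lambda,q}(z)$ and $f_{\lambda,q}(z')$ differ by $O(t)$. By \eqref{E1}, both $|z-p_i^+|$ and $|z'-p_i^-|$ are comparable to $|w-w_i^+|+t$. Comparing heights in \eqref{eq:height} therefore gives
\[
u(w)+4\sum_i\re\kappa_i\,\log|z-p_i^+|=O(t).
\]
Let $p_j^+$ be the nearest of the $p_i^+$ to $z$. Subtracting \eqref{E2}, and using \eqref{E1} and $t=\rho^4$, we get
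\[
u(w)-u(w_j^-)+4\re\kappa_j\,\log\frac{|z-p_j^+|}t+4\sum_{i\ne j}\re\kappa_i\,\log\frac{|z-p_i^+|}\rho=O(t).
\]
For $i\ne j$ the quotient $|z-p_i^+|/\rho$ is bounded away from zero, and every $\re\kappa_i/t$ has a positive limit. By \eqref{eq:well}, $|z-p_j^+|/t$ is bounded. Again \eqref{eq:neck} holds.

On the $j$-th neck, on both sides of the waist, we use the coordinate $\zeta=\alpha^2(z-p_j^+)/\kappa_j$. By \eqref{eq:neck}, the two points stay in a compact subset of $\CC^*$. On such sets $s\to(\alpha,-\alpha/\zeta)$ by \eqref{eq:phi}, $f_t\to(0,1)$, and $\kappa_j/|\kappa_j|\to1$. By \eqref{eq:wh}, the coordinates of $f_t$ satisfy
\[
|\kappa_j|^{-1}(dw,dh)\longrightarrow d\big(\zeta+1/\bar\zeta,\ 2\log|\zeta|\big).
\]
So, after a Euclidean translation and dilation, $f_t$ converges in $\Cscr^1$ on compact subsets of $\CC^*$ to the standard embedding of a catenoid. It is then injective on each such set for small $t$. This contradiction completes the proof.
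\end{proof}

Our first application uses a contact of type \ref{II}.

\begin{theorem}\label{th:three}
For every $g\ge0$ there is an embedded configuration of genus $g$ with three punctures.
\end{theorem}

\begin{proof}
For $0<\mu<1$, take a single vertex with $M_v=\CC^*$ and $s=\frac12\sqrt{1-\mu^2}\,(1/z,1)$. Equation \eqref{eq:mu} holds with this $\mu$ at both punctures. The matrix in \eqref{eq:fuchs} is constant, and \eqref{eq:Phi} holds with
\[
\Phi=\frac1{2\sqrt\mu}\begin{pmatrix}1-\mu&1+\mu\\-1-\mu&\mu-1\end{pmatrix}.
\]
With $z=e^{r+\ii\theta}$, the map $f=FF^*$ is the catenoid cousin
\begin{align*}
4\mu\,x_0&=(1-\mu)^2\cosh((1+\mu)r)+(1+\mu)^2\cosh((1-\mu)r),\\
-4\mu\,x_3&=(1-\mu)^2\sinh((1+\mu)r)+(1+\mu)^2\sinh((1-\mu)r),\\
-2\mu\,(x_1+\ii x_2)&=(1-\mu^2)\cosh(\mu r)\,e^{-\ii\theta}.
\end{align*}
It is injective because $x_3$ is strictly monotone in $r$. It is also regular. Indeed, \ref{R1} and \ref{R2} are clear. A spine is a single loop, whose transport for a nearby parameter has the eigenvalues $-e^{\pm\pi\ii\mu}$ with $\mu^2=1-4\det(d_v,c_v)$, by \eqref{eq:fuchs}. This $\mu$ is a holomorphic submersion of the parameter, so \ref{R3} follows from Remark \ref{rem:loop}.

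Apply the orientation preserving isometry, smooth in $\mu$, after which the half-space coordinates are given by
\[
1/h=(x_0+x_1)/\mu,\qquad w/h=-x_3-\ii x_2 .
\]
Then $f(1)=(0,1)$, $[s(1)]=0$, and the ideal points of the punctures are $\pm\mu$. Expanding in $r$ gives
\[
\frac{4\mu^2}h=4\mu^2+\sum_{n\ge1}\frac{C_n\,r^{2n}}{(2n)!}+2(1-\mu^2)(1-\cos\theta)\cosh(\mu r),
\]
where
\[
C_n=(1-\mu^2)^2\big((1+\mu)^{2n-2}+(1-\mu)^{2n-2}\big)-2(1-\mu^2)\mu^{2n}.
\]
In particular $C_1=2(1-\mu^2)(1-2\mu^2)$. For $\mu^2=1/2$ we have $C_1=0$ and
\[
4C_n=(1+\mu)^{2n-2}+(1-\mu)^{2n-2}-2\mu^{2n-2}\ge2\quad\text{for }n\ge2 .
\]
So this catenoid cousin lies strictly below the horosphere $h=1$, except at $z=1$.

Near $z=1$ we have $w=\frac{1-\mu^2}{2\mu}(r-\ii\theta)$ to first order. The surface is a graph $h=u^-(x,y)$ there, and $u^-$ is even in $x$ and in $y$ by the symmetries $r\mapsto-r$ and $\theta\mapsto-\theta$. The coefficient of $x^2$ in $u^-$ is
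\[
\varepsilon=\frac{2\mu^2-1}{1-\mu^2},
\]
and we may use $\varepsilon$ instead of $\mu$ as the parameter of the family. By Taylor's formula, $u^-=1+\varepsilon x^2-x^4P-y^2Q$ with $P$ and $Q$ smooth in $(\varepsilon,x,y)$. We have $P_0>0$ because $C_2>0$, and $Q_0>0$ because of the term with $1-\cos\theta$.

Let $(\lambda^0,f^0)$ be the disjoint union of the catenoid cousin with $\mu^2=1/2$ and the horosphere $h=1$. The latter is given by a second vertex with $M_v=\CC$ and $s=(1,0)$. It adds no period equations, so the union is regular, and it has exactly one contact. Put $k=g+1$. Let $(\lambda_t^0,f_t^0)$ consist of the catenoid cousin with $\varepsilon=\eta(k,P_0)\rho^2$ and the horosphere $h=1+(k+3)\ell$. Then the contact is of type \ref{II}. Theorem \ref{th:glue} gives an embedded configuration whose surface consists of $\CC^*$ and $\CC$ joined by $g+1$ necks.
\end{proof}

The second application uses contacts of type \ref{I} to change the topology far out on the ends.

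\begin{theorem}\label{th:moves}
Let $(\lambda,f)$ be an embedded configuration, $R\subset M_\lambda$ a smoothly bounded compact domain, and $\BB\subset\HH^3$ a compact set disjoint from $f(M_\lambda\setminus\mathring R)$. Consider the following operations on $M_\lambda\setminus\mathring R$.
\begin{enumerate}[label=\rm(\Alph*)]
\item\label{A} Choose a puncture, and add one more puncture to the component containing it.
\item\label{B} Choose two distinct punctures, join the components containing them by a tube (a handle, if they coincide), and puncture the tube a positive number of times. This number is not prescribed.
\end{enumerate}
For either operation, and for all $\varepsilon>0$ and $r\in\NN$, there is an embedded configuration $(\lambda',f')$ such that $M_{\lambda'}\supset R$ is, as an oriented smooth surface, the result of the operation, $\|f'-f\|_{r,R}<\varepsilon$, and $f'(M_{\lambda'}\setminus\mathring R)\cap\BB=\varnothing$.
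\end{theorem}

\begin{proof}
Take the horoball of Lemma \ref{lem:balls}\ref{b1} for \ref{A}, and the chain of Lemma \ref{lem:balls}\ref{b2} for \ref{B}, using punctured discs which miss $R$ and the $D_e$. For each horoball add an isolated vertex with $M_v=\CC$ and a constant spinor $c_v$ such that $[c_v]$ is its centre. Extend $f$ by a solution of \eqref{eq:f} which parametrizes the horosphere. The new components have $\mu=1$ and add no period equations. We get a regular configuration with connected image, which is injective except for finitely many disjoint contacts.

Define $(\lambda_t^0,f_t^0)$ by keeping $f$ and moving each new horosphere a distance $\ell$ towards its centre. Every contact is then of type \ref{I}, with $\vartheta=1$ or $\vartheta=2$. Apply Theorem \ref{th:glue}. The topology is as claimed by \ref{ga}. The closure in the ball model of the union of $f(M_\lambda\setminus\mathring R)$ and the horospheres misses $\BB$. So the other two claims follow from \ref{gb} for small $t$.
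\end{proof}

\section{From configurations to surfaces of arbitrary topology}\label{sec:proofs}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{th:finite}]
Start with the configuration of Theorem \ref{th:three}, and apply operation \ref{A} of Theorem \ref{th:moves} $n-3$ times, with $R$ a disc and $\BB=\varnothing$. The result is a proper embedding by Lemma \ref{lem:ends}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:infinite}]
Let $S$ be the given surface. Fix an orientation, a Riemannian metric, and an exhaustion of $S$ by compact sets $K_n$. Call a smoothly bounded compact connected domain $R\subset S$ \emph{tame} if each component of $S\setminus\mathring R$ is noncompact, and either has infinite genus or is planar with connected boundary. We need two topological facts.
\begin{enumerate}[label=\rm(T\arabic*)]
\item\label{T1} Every compact set lies in the interior of a tame domain whose complementary components all have connected boundary.
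\item\label{T2} Let $V$ be such a component, of infinite genus. For all $g\ge0$ and $b\ge1$, $V$ contains a compact connected surface of genus $g$, bounded by $bV$ and $b$ further circles, whose complement in $V$ is connected and of infinite genus.
\end{enumerate}
For \ref{T1}, recall that $S$ has a canonical exhaustion, that is, one by domains whose complementary components are noncompact and have connected boundary \cite[Chapter I]{AS}. Take a large member of it. In each complementary component of finite genus, add the part that lies in a much larger member, so as to absorb the genus. For \ref{T2}, take in $V$ a compact connected surface of genus $g+b-1$ bounded by $bV$ and one more circle. Cut it along $b$ circles into a piece of genus $g$ containing $bV$ and a connected planar piece containing the other circle.

Let $\BB_n$ be the closed ball of radius $n$ about a fixed point of $\HH^3$, and let $\BB_0=\varnothing$. We construct tame domains $R_n\subset S$, embedded configurations $f_n\colon M_n\to\HH^3$, orientation preserving embeddings $R_n\subset M_n$, and numbers $\varepsilon_n>0$ with the following properties.
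\begin{enumerate}[label=\rm(\alph*$_n$)]
\item $M_n\setminus\mathring R_n$ is a disjoint union of once punctured discs, which $f_n$ maps into $\HH^3\setminus\BB_n$.
\item $R_{n-1}\cup K_n\subset\mathring R_n$.
\item $\|f_n-f_{n-1}\|_{n,R_{n-1}}<\varepsilon_{n-1}$ and $\varepsilon_n<\varepsilon_{n-1}/2$.
\item Every smooth map $f\colon R_n\to\HH^3$ with $\|f-f_n\|_{1,R_n}\le2\varepsilon_n$ is an embedding and maps $R_n\setminus\mathring R_{n-1}$ into $\HH^3\setminus\BB_{n-1}$. Moreover, in the metric induced by $f$, some smooth function which is $1$ on $R_{n-1}$ and $0$ near $bR_n$ has Dirichlet integral less than $1/n$.
\end{enumerate}

For $n=0$ we only need (a$_0$), and we put $\varepsilon_0=1$. If $S$ has infinite genus, let $R_0$ be a disc and $f_0$ a horosphere. Otherwise $S$ has infinitely many ends, and \ref{T1} gives a tame $R_0$ with the genus of $S$ and at least three boundary circles. Then the proof of Theorem \ref{th:finite} provides $f_0$.

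Assume that step $n-1$ is done. By \ref{T1} choose $R'$ containing $R_{n-1}\cup K_n$ in its interior. Let $\Omega$ be a component of $S\setminus\mathring R_{n-1}$. The surface $R'\cap\Omega$ is connected, because $\Omega$ is obtained from it by attaching pieces along single circles. Let $g_\Omega$ be its genus and $b_\Omega\ge1$ the number of its boundary circles not in $b\Omega$. By (a$_{n-1}$), each circle of $b\Omega$ bounds a punctured disc in $M_{n-1}\setminus\mathring R_{n-1}$. For each $\Omega$ in turn, we modify these discs by finitely many applications of Theorem \ref{th:moves}, always with $R=R_{n-1}$ and $\BB=\BB_{n-1}$.

If $\Omega$ is planar, there is only one such disc, and we apply \ref{A} to it $b_\Omega-1$ times.

If $\Omega$ has infinite genus, we first use \ref{B} to join all its discs into one component. We apply \ref{A} once, so that this component has at least two punctures. We then apply \ref{B} within the component until it has genus $g'\ge g_\Omega$ and $b'\ge b_\Omega$ punctures. Some component $V\subset\Omega$ of $S\setminus\mathring R'$ has infinite genus. Using \ref{T2} with $g=g'-g_\Omega$ and $b=b'-b_\Omega+1$, we enlarge $R'$ inside $V$. The new domain is still tame, and its part in $\Omega$ has genus $g'$ and $b'$ boundary circles not in $b\Omega$.

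Let $R_n$ be the domain and $f_n\colon M_n\to\HH^3$ the configuration obtained in this way. Then (b$_n$) holds and $f_n(M_n\setminus\mathring R_{n-1})$ misses $\BB_{n-1}$. The first inequality in (c$_n$) holds if all the approximations are close enough. For each $\Omega$, one component of $M_n\setminus\mathring R_{n-1}$ has boundary $b\Omega$. It has the genus of $R_n\cap\Omega$, and as many punctures as there are circles in $bR_n\cap\Omega$. By the classification of compact oriented surfaces, the inclusion $R_{n-1}\subset M_n$ extends to a diffeomorphism of $R_n$ onto the complement in $M_n$ of arbitrarily small discs about the punctures.

The map $f_n$ is proper and points have zero capacity. So we can take these discs so small that (a$_n$) holds and $f_n$ itself has the properties in (d$_n$). Those properties are open in the $\Cscr^1$ topology, and we choose $\varepsilon_n<\varepsilon_{n-1}/2$ accordingly. This closes the induction.

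By (b$_n$) and (c$_n$), the maps $f_n$ converge smoothly on compact sets to a map $f\colon S\to\HH^3$ with $\|f-f_n\|_{1,R_n}\le2\varepsilon_n$ for all $n$. By (d$_n$), $f$ is an injective immersion, and it is $\CMC$ as a smooth limit of $\CMC$ immersions. Also by (d$_n$), $f^{-1}(\BB_n)\subset R_n$ for every $n$, so $f$ is a proper embedding. The last part of (d$_n$) shows that every compact subset of $S$ has zero capacity in the induced metric, which means that $S$ is parabolic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Surfaces of finite positive genus with one or two ends are excluded by \cite{CHR,dCL,LR}, as recalled in the introduction. The plane and the annulus are realized by the horosphere and the embedded catenoid cousins. The remaining surfaces of finite type are covered by Theorem \ref{th:finite}, and those of infinite type by Theorem \ref{th:infinite}.
\end{proof}

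\begin{proof}[Proof of Corollary \ref{co:cantor}]
Apply Theorem \ref{th:infinite} to the complement of a Cantor set in a closed orientable surface of genus $g$. With the induced conformal structure this is a parabolic Riemann surface of genus $g$. Having finite genus, it is biholomorphic to a domain $M\setminus C$ in a compact Riemann surface $M$ of the same genus \cite{Bochner}. By parabolicity the compact set $C$ is polar, hence totally disconnected. Therefore $C$ is homeomorphic to the space of ends of $M\setminus C$, which is a Cantor set.
\end{proof}

\end{document}
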